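\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}

\title{Hamiltonian loops on tori and pseudoisotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Floer homology detects no Hamiltonian loops on a symplectically aspherical manifold. We show that such loops nonetheless exist in abundance: for any linear symplectic torus $Y$ of dimension at least $24$, the group $\pi_1\Ham(Y)$ is not finitely generated. More generally, in a stable range $\pi_j\Ham(Y)$ contains infinitely many copies of $\pi_{j+2}$ of the smooth Whitehead spectrum of a point, all of which die in $\Diff(Y)$. The classes are built from a symplectic version of barbell maps. They are detected by the parametrised Whitehead torsion of action functionals on spaces of non-contractible loops. As a by-product, we find an exotic compactly supported symplectomorphism of a subcritical Weinstein manifold.
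\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
Let $(Y,\omega)$ be a closed symplectic manifold. Non-contractible loops in $\Ham(Y)$ typically come from circle actions, and are detected by Seidel's representation \cite{Sei}. When $\omega$ and $c_1$ vanish on $\pi_2(Y)$, there are no Hamiltonian circle actions and the representation is trivial, cf.\ \cite{Sch}. To our knowledge, no such manifold has been shown to carry a non-contractible Hamiltonian loop. The basic test case is a torus, and here the low-dimensional evidence suggests rigidity: $\Ham(T^2)$ is contractible, as are the compactly supported symplectomorphism groups of $\bC^*\times\bC$ and $T^*T^2$ \cite{Eva,Wen}.

Porcelli and Smith \cite{PS1} lift Floer theory to ring spectra, in order to see features of Lagrangians and symplectomorphisms that Floer homology misses. We pursue the same aim in a situation where the Floer homotopy types in question are contractible, and what remains is their parametrised Whitehead torsion. There are three steps:
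\begin{enumerate}
\item to a family of Hamiltonians with no periodic orbits in a given free homotopy class, we associate a family of pseudoisotopies;
\item using the circle action on a free loop space, we extract an obstruction to contracting a family of symplectomorphisms;
\item we realise the obstruction by families of \emph{symplectic barbells}.
\end{enumerate}
All of the analysis is finite-dimensional.

\subsection{Results}

\begin{thm}\label{thm:torus}
Let $Y$ be a $2n$-dimensional torus with a linear symplectic form.
\begin{enumerate}
\item If $n\ge 12$, then $\pi_1\Ham(Y)$ is not finitely generated: it contains an infinite direct sum of copies of $\bZ/2$.
\item If $n\ge 17$, then $\pi_3\Ham(Y)$ contains a free abelian group of infinite rank.
\end{enumerate}
Both subgroups map to zero in the homotopy groups of $\Diff(Y)$.
\end{thm}

This is a special case of a statement in all degrees. Let $\Wh^{\Diff}(*)$ be the smooth Whitehead spectrum of a point, so that the algebraic $K$-theory of the sphere spectrum splits as $\mathbb{S}\vee\Wh^{\Diff}(*)$. Set
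\[
P_j=\pi_{j+2}\Wh^{\Diff}(*).
\]
These groups are finitely generated \cite{Dwy}. One has $P_1=\bZ/2$ and $P_3=\bZ$, and $P_{4i-1}$ has rank one for every $i\ge1$ \cite{BW,Rog,BM}.

\begin{thm}\label{thm:main}
Let $j\ge1$ and $n\ge\max(2j+10,\,3j+8)$. Let $Y=\bR^{2n}/\Lambda$, where $\Lambda\ne0$ is a discrete group of translations. There is a homomorphism
\[
\bigoplus_{\mathbb{N}}P_j\longrightarrow \pi_j\Ham_c(Y)
\]
whose composition to $\pi_j\Symp_c(Y)$ is injective, and whose composition to $\pi_j\Diff_c(Y)$ is zero.
\end{thm}

\begin{ex}
Besides tori, the theorem applies to $T^*T^n$ and to $\bC^*\times\bC^{n-1}$. Thus the results of \cite{Eva,Wen} recalled above fail in high dimensions, already on fundamental groups.
\end{ex}

\begin{rmk}
Pseudoisotopy theory also makes $\pi_0\Diff(T^n)$ infinitely generated for large $n$ \cite{Hat,HS}. Our classes are smoothly trivial, so they are not inherited from that phenomenon, although they are organised in a similar way.
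\end{rmk}

\begin{rmk}
We do not decide whether $\pi_0\Symp(Y)\to\pi_0\Diff(Y)$ is injective. The corresponding input would be $P_0$, which vanishes by Cerf's theorem \cite{Cer}. The bounds on $n$ come from Igusa's stability theorem and are unlikely to be sharp.
\end{rmk}

\begin{rmk}
Several of the ingredients are borrowed. Eliashberg and Gromov \cite{EG} observed that a function without critical points gives a pair of disjoint Lagrangians which remembers its pseudoisotopy class. Related uses of pseudoisotopy theory for Lagrangians include \cite{Kra,CP} and the counterexample to the nearby Lagrangian conjecture in \cite{OAI}. Taking the monodromy of a family of two-component links, and then re-embedding the link complement, is modelled on the barbell diffeomorphisms of Budney and Gabai \cite{BG}. Our obstruction was suggested by the view of the open-closed map as a trace, related to a free loop space, in \cite{PS1,PS2}. None of these works is used logically.
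\end{rmk}

\subsection{Applications}

\noindent\textbf{Fibrations and symplectic forms.} Loops in $\Ham(Y)$ clutch Hamiltonian fibrations over $S^2$, and Moser's argument relates them to families of symplectic forms.

\begin{cor}\label{cor:forms}
Let $(Y,\omega)$ be a linear symplectic torus of dimension $2n\ge24$.
\begin{enumerate}
\item There are infinitely many non-isomorphic bundles over $S^2$ with fibre $Y$ and structure group $\Ham(Y)$ which are trivial as smooth bundles.
\item Let $\mathcal S$ be the space of symplectic forms on $Y$ isotopic to $\omega$. Then $\pi_2\mathcal S$ is not finitely generated. If $n\ge17$, then $\pi_4\mathcal S\otimes\bQ$ is infinite-dimensional.
\end{enumerate}
\end{cor}

In a complementary direction, smooth barbell diffeomorphisms have recently been used to produce non-isotopic symplectic forms on $T^4$ \cite{T4}.

\medskip
\noindent\textbf{Subcritical manifolds.} A subcritical Weinstein manifold contains no closed exact Lagrangians, so its compact Fukaya category is empty for every tangential structure of \cite{PS1}. It can still have exotic symplectomorphisms.

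\begin{cor}\label{cor:subcritical}
Let $n\ge12$, and let $W$ be the cotangent bundle of the complement of two points in $\bR^n$, a subcritical Weinstein manifold with two handles of index $n-1$. The kernel of $\pi_0\Symp_c(W)\to\pi_0\Diff_c(W)$ contains an element of order two.
\end{cor}

\section{Functions without critical points}\label{sec:functions}

From now on $j$ and $n$ are as in Theorem \ref{thm:main}. Families are parametrised by compact polyhedra, and all supports and bounds are uniform in the parameters.

\subsection{Tame functions}

For a compact manifold $M$, let $C(M)$ be the group of diffeomorphisms of $M\times[0,1]$ which are the identity near $M\times\{0\}\cup\partial M\times[0,1]$. It is homotopy equivalent to the space of functions on $M\times[0,1]$ which have no critical points and agree with the projection to $[0,1]$ near the boundary \cite{Cer}. We need a more flexible boundary condition.

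\begin{defn}
Let $E$ be $\bR^{N+1}$ or $S^1\times\bR^N$. A \emph{drift} on $E$ is a vector field $Z(w)=v+Kw$ on the Euclidean factor, where $K$ is symmetric and $0\ne v\in\ker K$. A \emph{tame function} is a smooth function $F\colon E\to\bR$ without critical points, together with a drift $Z$ such that $ZF>0$ outside a compact set.
\end{defn}

The flow of $Z$ identifies $E$ with $\bR\times v^\perp$. Choose a box in these coordinates whose interior contains $\{ZF\le0\}$. Consider the functions which agree with $F$ on the box, have positive derivative along $Z$ outside it, and equal the $\bR$-coordinate near infinity. They form a non-empty convex set. Hence for fixed $Z$ the space of tame functions is weakly equivalent to $C(D^N)$, respectively $C(S^1\times D^{N-1})$. The space of drifts is homotopy equivalent to a sphere of dimension at least $N-1$, so letting $Z$ vary makes no difference in the degrees we use.

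In particular, a sphere of tame functions has a class in the homotopy groups of the relevant pseudoisotopy group. We use three operations.
\begin{itemize}
\item \emph{Inclusion} $\iota\colon C(D^N)\to C(S^1\times D^{N-1})$ is induced by an arc in $S^1=\bR/\bZ$ which avoids $0$.
\item \emph{Juxtaposition} places two pseudoisotopies side by side in the disc factor. It is homotopic to the group multiplication.
\item \emph{Stabilisation} replaces $(F,Z)$ by $(F\pm y^2,\,Z\pm y\partial_y)$ on $E\times\bR$. The two signs are the two suspension maps of pseudoisotopy theory, and are interchanged by $F\mapsto -F$.
\end{itemize}

\begin{thm}[Igusa \cite{Igu}; Waldhausen--Jahren--Rognes \cite{WJR}]\label{thm:igusa}
If $N\ge\max(2j+9,\,3j+7)$, both stabilisations induce isomorphisms $\pi_jC(D^N)\to\pi_jC(D^{N+1})$, and $\pi_jC(D^N)\cong P_j$.
\end{thm}

We identify $P_j$ with $\pi_jC(D^{n-1})$, and write $\sigma$ for any iterated stabilisation.

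\subsection{Rotating a pseudoisotopy}

The next lemma is the geometric form of the Bass--Heller--Swan splitting, cf.\ \cite{BLR}. Assume $N\ge6$.

\begin{lem}\label{lem:BHS}
A family $G\colon\Pi\to C(S^1\times D^{N-1})$ determines a homotopy class $\partial G\colon \Pi\to BC(D^N)$. It is natural in $\Pi$, depends only on the homotopy class of $G$, and has the following properties.
\begin{enumerate}
\item If $G$ lies in the image of $\iota$, then $\partial G$ is null.
\item Let $\alpha\in\pi_jC(D^N)$, and let $G$ be the family over $S^1\times S^j$ obtained by rotating $\iota(\alpha)$ around the circle $r$ times. Then $\partial G$ is the collapse map to $S^{j+1}$ followed by $\pm r\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $D=D^{N-1}$. Lift each member of $G$ to the diffeomorphism $\tilde G$ of $\bR\times D\times[0,1]$ which is the identity on the bottom face. For large $k$, the region between $\{-k\}\times D\times[0,1]$ and $\tilde G(\{0\}\times D\times[0,1])$ is an $h$-cobordism on the disc $[-k,0]\times D$. These regions form a bundle over $\Pi$, whose fibres are products by the $h$-cobordism theorem. Increasing $k$ only adds a product. Let $\partial G$ classify this bundle.

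In case (1) every region is the standard product. For (2), represent $\iota(\alpha)$ by a family supported over a short arc. The region is the standard product except while the arc passes over $0$. During such a passage, the one lift of $\alpha$ which lies near $0$ identifies the standard product with the region. This identification is the identity at one end of the passage and is $\alpha$ at the other. So each of the $r$ passages contributes the same clutching function $\alpha^{\pm1}$.
\end{proof}

\subsection{Action functionals}

Write $(x,\xi)$ for coordinates on $\bR^{2n}=T^*\bR^n$, with Hamilton's equations $\dot x=\partial_\xi H$, $\dot\xi=-\partial_xH$. Let $T_z$ be translation by $z\in\bR^{2n}$. Set
\[
\nu=\partial_{\xi_2},\qquad \gamma=100\,\nu,\qquad X=\bR^{2n}/\bZ\gamma .
\]
All non-zero vectors are equivalent under the linear symplectic group, so the choice of $\gamma$ is only a normalisation. We work on $X$ until Section \ref{sec:unwrap}. Since $H^1_c(X)=0$, compactly supported symplectic isotopies of $X$ have compactly supported Hamiltonians. A compactly supported map of $X$ is always lifted to $\bR^{2n}$ so as to be the identity over the end of $X$.

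\begin{defn}
Let $H(\theta,w)$ be a Hamiltonian on $X$, piecewise continuous in $\theta\in[0,1]$, with bounded first and second derivatives in $w$. It is \emph{admissible} if it comes with a vector $v\perp\gamma$ such that, outside a compact set, $\partial_vH$ is a function of $\theta$ alone, with negative integral. It is \emph{free} if its time-one map on $\bR^{2n}$ has no fixed points.
\end{defn}

We use a Fourier approximation to the action functional, in the spirit of \cite{CZ}. Trigonometric polynomials $S^1\to\bR^{2n}$ of degree at most $m$ and mean zero split as $E_+\oplus E_-$, with $Q(w)=\int\xi\,dx$ positive definite on $E_+$ and negative definite on $E_-$. On $E=X\times E_+\times E_-\cong S^1\times\bR^N$, with points $w=w_0+w_++w_-$, define
\[
F_H(w)=Q(w_++w_-)-\int_0^1H(\theta,w(\theta))\,d\theta,\qquad Z=\kappa v+w_+-w_- .
\]

\begin{lem}\label{lem:action}
Let $H$ range over a family of admissible Hamiltonians.
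\begin{enumerate}
\item If they are free, then $(F_H,Z)$ is tame for $\kappa$ and $m$ large.
\item If the average $\bar H=\int H\,d\theta$ has no critical points, then for small $\mu>0$ the family $F_{\mu H}$ is homotopic through tame functions to $Q-\bar H$.
\item Let $H=H_0+H_1+H_2$, where $H_0$ is a time-dependent multiple of $x_2$, the terms $H_1,H_2$ are compactly supported, and each $H_0+H_i$ is admissible and free. Let $y\notin\operatorname{span}(\partial_{x_2},\nu)$. After $H_2$ is translated by a large multiple of $y$, the family $F_H$ is homotopic to the juxtaposition of $F_{H_0+H_1}$ and $F_{H_0+H_2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\ell=\|w-w_0\|_{L^2}$. There are constants $c,c'>0$ with
\begin{equation}\label{eq:drift}
ZF_H\ \ge\ c\,\ell^2-c'\ell-\kappa\int\partial_vH(\theta,w(\theta))\,d\theta .
\end{equation}
For fixed $\kappa$ this is positive when $\ell$ is large. When $\ell$ is bounded and $w_0$ is large, the integral is a fixed negative number, so \eqref{eq:drift} is positive if $\kappa$ is large.

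At a critical point, $\dot w$ is the Fourier truncation of $X_H(w)$, so it is bounded in $L^2$ independently of $m$. Also $\int\partial_vH=0$, so the loop meets a fixed compact set. If there were critical points for arbitrarily large $m$, a subsequence would converge uniformly to a contractible $1$-periodic orbit.

(2) Replace $w$ by $w_0+\tau(w-w_0)$ in the Hamiltonian term, for $\tau\in[0,1]$. A critical point has $w-w_0=O(\mu)$, and hence $\nabla\bar H(w_0)=O(\mu)$. This is impossible for small $\mu$, because admissibility bounds $|\nabla\bar H|$ from below. Finally, rescale $\mu\bar H$ to $\bar H$.

(3) Critical loops have diameter bounded independently of $m$. Once the two supports are further apart than this, a critical point of $F_H$ is one of some $F_{H_0+H_i}$. So we may fix $m$ and continue to translate. By \eqref{eq:drift}, loops in $\{ZF_H\le0\}$ then also have bounded diameter. Eventually this set is the union of the corresponding sets for the two functions $F_{H_0+H_i}$, and $F_H$ agrees with these functions near them. The two sets lie over distant regions of $v^\perp$. Linear interpolation joins $F_H$ to the juxtaposition.
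\end{proof}

We will speak of a map of $\bR^{2n}$ as being free, and of the class $[\,\cdot\,]\in\pi_jC(S^1\times D^{N-1})$ of a sphere of free maps, whenever generating Hamiltonians are understood. A composite is generated by concatenating Hamiltonians. Only finitely many compact families occur in the proof. We fix $m$ at the very end, large enough for all of them and divisible by $4$.

\section{An obstruction from the free loop space}\label{sec:obstruction}

Let $\tilde U\subset\bR^{2n}$ be an open set which is disjoint from its translates by non-zero elements of $\bZ\gamma$, and let $U$ be its image in $X$. If $\varphi$ has compact support in $U$, its lift preserves each $\tilde U+k\gamma$ and is the identity elsewhere. So $T_{r\gamma}\varphi$ has no fixed points for any integer $r\ge1$.

\begin{prop}\label{prop:obstruction}
Let $\varphi_p$, $p\in S^j$, be a based family of symplectomorphisms with compact support in $U$. Suppose it is nullhomotopic in $\Symp_c(X)$, and use a nullhomotopy to supply generating Hamiltonians. Let $r\ge1$, and assume that
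\begin{enumerate}
\item $[T_{r\gamma}\varphi]=\iota(\alpha)$ for some $\alpha\in\pi_jC(D^N)$;
\item if $j=1$, the tame functions of $T_{r\gamma}\varphi_{p}\varphi_{p'}$, for $(p,p')\in S^1\times S^1$, are homotopic to the juxtaposition of those of $T_{r\gamma}\varphi_{p}$ and $T_{r\gamma}\varphi_{p'}$.
\end{enumerate}
Then $r\alpha=0$.
\end{prop}

\begin{proof}
We extend the family of tame functions from $S^j$ to the free loop space $\cL S^{j+1}$, compatibly with the circle actions.

Write $S^j=\bR^j\cup\{\infty\}$ and $S^{j+1}=(\bR^j\times\bR)\cup\{\infty\}$. Let the nullhomotopy be $\varphi_{p,t}$. It is the identity for $t\le0$ or $p$ large, and equals $\varphi_p$ for $t\ge1$. Let $\Theta^0$ and $\Theta^1$ be the Hamiltonian-valued $1$-forms on $\bR^j\times\bR$ which generate $\varphi_{p,t}$ and $\varphi_{p,t}\varphi_p^{-1}$ respectively. Choose $\varsigma(t)$ equal to $0$ for $t\le0$ and to $1$ for $t\ge1$, and set
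\[
\Theta=(1-\varsigma)\Theta^0+\varsigma\,\Theta^1 .
\]
This form is compactly supported, so it extends to $S^{j+1}$. Let $w$ be a point outside the supports of the $\varphi_p$. The section $(p,t)\mapsto\varphi_{p,t}(w)$ is parallel for both $\Theta^0$ and $\Theta^1$, and therefore for $\Theta$.

A smooth loop $c$ in $S^{j+1}$ gives a $1$-periodic Hamiltonian $H^c=\Theta(\dot c)$. By the last observation, its time-one map is conjugate in $\Symp_c(X)$ to a map supported in $U$. The Hamiltonian
\[
-100\,r\,x_2+H^c(\theta,\,w-\theta r\gamma)
\]
generates this map followed by $T_{r\gamma}$, so it is admissible and free. Let $\cA(c)$ be its tame function. (This is defined on any given compact family of loops once $m$ is large, which is all we use.) Then:
\begin{itemize}
\item $\cA$ is constant on the constant loops $S^{j+1}\subset\cL S^{j+1}$.
\item The meridians $c_p$, which run along $\{p\}\times\bR$, give the standard map $S^j\to\Omega S^{j+1}$. The Hamiltonian $H^{c_p}$ generates $t\mapsto\varphi_{p,t}$. After reparametrising time, $\cA(c_p)$ therefore represents $\iota(\alpha)$.
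\item A change of variable shows that $\cA(c(\cdot+\vartheta))=\cA(c)\circ\rho_\vartheta$, where
\[
(\rho_\vartheta w)(\theta)=w(\theta-\vartheta)+\vartheta r\gamma .
\]
\end{itemize}
The loop $\rho_\vartheta$ turns the circle factor of $E$ around $r$ times. It acts on $E_\pm$ by loops in $SO(E_\pm)$, which are contractible because $nm(m+1)/2$ is even. Consider
\[
\mathrm{rot}\colon S^1\times S^j\to\cL S^{j+1},\qquad(\vartheta,p)\mapsto c_p(\cdot+\vartheta).
\]
By Lemma \ref{lem:BHS}(2), $\partial\cA\circ\mathrm{rot}$ is the collapse map followed by $\pm r\alpha$. Since $BC(D^N)$ is an $H$-space under juxtaposition, it suffices to show that this composite is null.

The inclusion $\Omega S^{j+1}\vee S^{j+1}\to\cL S^{j+1}$ is $2j$-connected. So $\mathrm{rot}$ deforms into the wedge of the constant loops and the $(j+1)$-skeleton of $\Omega S^{j+1}$. The map $\partial\cA$ is null on the constant loops. If $j\ge2$ the skeleton is $S^j$, on which $\partial\cA$ is null by Lemma \ref{lem:BHS}(1).

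If $j=1$ the skeleton has one further cell, of dimension two. It is covered with degree one by the torus of products $c_p\cdot c_{p'}$. By (1) and (2), the restriction of $\cA$ to this torus deforms into the image of $\iota$, so $\partial\cA$ is null on the torus. As $BC(D^N)$ is simply connected \cite{Cer}, it is null on the skeleton too.
\end{proof}

\section{Symplectic barbells}\label{sec:barbells}

\subsection{Construction}

Let $a=0$ and $a'=10e_1$ in $\bR^n$, and let $W=T^*(\bR^n\setminus\{a,a'\})$. Represent $\alpha\in P_j$ by a family of functions without critical points
\[
f_{b,s}(\xi)=\langle a',\xi\rangle-h_{b,s}(\xi),\qquad (b,s)\in D^{j-1}\times[0,1],
\]
where $h_{b,s}$ is compactly supported and vanishes near the boundary of the parameter space. Thus $\nabla h_{b,s}$ never equals $a'$. Let $\chi$ be a bump function on $\bR^n$, equal to $1$ near $0$ and supported in a ball about $0$ of radius less than $\min|\nabla f|$.

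For $t\in[0,1]$, let $\phi_{b,s,t}$ be the flow, with $s$ as time, of the compactly supported Hamiltonian
\[
t\,\partial_sh_{b,s}(\xi)\cdot\chi\big(x-t\nabla h_{b,s}(\xi)\big).
\]
It has the following properties.
\begin{enumerate}
\item[(B1)] $\phi_{b,s,t}$ is the identity if $s=0$, if $t=0$, or if $b\in\partial D^{j-1}$.
\item[(B2)] Near the fibre $T_a^*$, it is the shear $(x,\xi)\mapsto(x+t\nabla h_{b,s}(\xi),\xi)$. In particular $\phi_{b,1,t}$ is the identity there.
\item[(B3)] $\phi_{b,s,1}$ is the identity near $T^*_{a'}$.
\end{enumerate}

\begin{defn}
The \emph{barbell} of $\alpha$ is the family $\psi_b=\phi_{b,1,1}\in\Symp_c(W)$. Its \emph{standard isotopy} in $\Symp_c(\bR^{2n})$ is $s\mapsto\phi_{b,s,1}$.
\end{defn}

A homotopy of $f$ gives a homotopy of $\psi$, and concatenation in $s$ corresponds to composition. We therefore have a homomorphism $P_j\to\pi_{j-1}\Symp_c(W)$.

\begin{lem}\label{lem:smooth}
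The barbell is trivial in $\pi_{j-1}\Diff_c(W)$.
\end{lem}

\begin{proof}
Let $G=G_{b,s}$ be the diffeomorphism of $\bR^n$ which is the identity for $\xi_1\ll0$ and carries $\partial_1$ to $10\nabla f/|\nabla f|^2$. Then $G-\mathrm{id}$ is bounded, and $\partial_1G=e_1$ outside a compact set. The difference quotients $\lambda^{-1}(G(\xi+\lambda e_1)-G(\xi))$ vanish nowhere, and each equals $e_1$ outside a compact set. They tend to $\partial_1G$ as $\lambda\to0$, and uniformly to $e_1$ as $\lambda\to\infty$. It follows that the family $\nabla h_{b,s}$ is nullhomotopic through families of compactly supported maps $u_{b,s}\colon\bR^n\to\bR^n\setminus\{a'\}$.

For any such $u$, and $\chi$ of small support, integrating $\chi(x-u_{b,s}(\xi))\,\partial_su_{b,s}(\xi)\cdot\partial_x$ over $s\in[0,1]$ gives a family in $\Diff_c(W)$. For $u=0$ it is trivial. For $u=\nabla h$, this vector field agrees with the one defining $\phi_{b,s,1}$ near the moving image of $T_a^*$ and near $T_{a'}^*$. Linear interpolation between the two vector fields completes the nullhomotopy.
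\end{proof}

Let $B,B'$ be the closed unit balls about $a,a'$, with boundaries $A,A'$, and let $J$ be the segment from $e_1$ to $9e_1$. We regard
\[
\Gamma_0=A\cup J\cup A',\qquad\Gamma_1=\Gamma_0\cup B',\qquad\Gamma_2=\Gamma_1\cup B
\]
as subsets of the zero section. They are spines of $\bR^n\setminus\{a,a'\}$, $\bR^n\setminus\{a\}$ and $\bR^n$. We can arrange that $\psi_b$, $\phi_{b,1,t}$ and $\phi_{b,s,t}$ are supported in any given neighbourhoods of $\Gamma_0$, $\Gamma_1$ and $\Gamma_2$ respectively. To do so, first \emph{compress}: conjugate by the cotangent lift of an isotopy of $\bR^n$ which is fixed near $a$ and $a'$. Then conjugate by $(x,\xi)\mapsto(x,\eps\xi)$, an operation we write as $\phi\mapsto\phi^\eps$. Neither step changes the class of $\psi$.

A statement holds for \emph{thin} barbells if it holds after compressing sufficiently and then taking $\eps$ small. We regard thin barbells as maps of $X$.

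\subsection{Recovering the pseudoisotopy}

Let $q\colon\bR^n\to\bR$ be a radial convex function with bounded first and second derivatives, equal to $|x|^2/2$ for $|x|\le100$. For $\zeta=(\rho,\rho')\in[0,\infty)^2$ put $x_\rho=-\rho e_1$ and $y_{\rho'}=a'+\rho'e_1$. Let $V_\zeta$ be the time-one map of $-(10+\rho+\rho')\xi_1$ followed by that of $q(x-x_\rho)$:
\[
V_\zeta(x,\xi)=\big(x-y_{\rho'}+x_\rho,\ \xi-\nabla q(x-y_{\rho'})\big).
\]
It is admissible, with $v=\partial_{\xi_1}$, and free.

\begin{prop}\label{prop:model}
Let $D^2$ be a small disc of values of $\zeta$ centred at $(1,1)$. For a thin barbell with its standard isotopy, $V_\zeta\psi_b$ is free over $\partial(D^{j-1}\times D^2)$, and has class $\pm\iota(\sigma\alpha)$.
\end{prop}

\begin{proof}
Let $\varphi\in\Symp_c(\bR^{2n})$. At a fixed point of $V_\zeta\varphi^\eps$ we have
\[
\varphi^\eps(x,\xi)=\big(x+y_{\rho'}-x_\rho,\ \xi+\nabla q(x-x_\rho)\big).
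\]
So the point lies in the support of $\varphi^\eps$, and $x=x_\rho+O(\eps)$. Letting $\eps\to0$, we see that $V_\zeta\varphi^\eps$ is free for small $\eps$, uniformly in families, provided
\begin{equation}\label{eq:disjoint}
\varphi(T^*_{x_\rho})\cap T^*_{y_{\rho'}}=\emptyset .
\end{equation}
The first three steps below deform the family while preserving \eqref{eq:disjoint}.

\emph{Step 1.} For a compressed barbell, \eqref{eq:disjoint} can fail only when both fibres meet the support, so only in the interior of $D^2$. Enlarge $D^2$ to a square $[0,L]^2$, where $L$ is so large that $x_L$ and $y_L$ lie beyond all supports. On the boundary of the square, one of the two fibres is fixed throughout the compression. So we may undo the compression.

\emph{Step 2.} Take $\varphi=\phi_{b,s,t}$. By (B1)--(B3), condition \eqref{eq:disjoint} holds whenever $(s,\rho)$ or $(t,\rho')$ lies in the subset
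\[
\{(1,0)\}\ \cup\ \big(\{0\}\times[0,L]\big)\ \cup\ \big([0,1]\times\{L\}\big)
\]
of the rectangle $[0,1]\times[0,L]$. The sides $\{1\}\times[0,L]$ and $[0,1]\times\{0\}$ are homotopic as paths from $(1,0)$ to the remainder of this subset. Apply this homotopy to both pairs of variables. We arrive at the family $V_{(0,0)}\phi^\eps_{b,s,t}$, with $(b,s,t)\in\partial(D^{j-1}\times[0,1]^2)$.

\emph{Step 3.} Let $\beta(x)$ be a compactly supported function equal to $1$ for $|x|\le1+\sup|\nabla h|$. The time-one map of $t\beta(x)h_{b,s}(\xi)$ is the identity for $s=0$, and agrees with $\phi_{b,s,t}$ near $T_a^*$. Interpolate linearly between the vector fields which generate these two families in the $s$-direction. This does not change the image of $T_a^*$, so it preserves \eqref{eq:disjoint}. The new family is the identity except on the face $t=1$. As the parameter space is contractible, we may take its generating isotopy in the $t$-direction instead.

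\emph{Step 4.} We are left with the family over $(b,s)$ of Hamiltonians $H$ obtained by concatenating
\[
\beta(x)h^\eps_{b,s}(\xi),\qquad-\langle a',\xi\rangle,\qquad q(x),
\]
where $h^\eps(\xi)=\eps h(\xi/\eps)$. For small $\eps$, every $\mu H$ with $0<\mu\le1$ is free. Indeed, the $\xi$-component of the fixed point equation gives $\nabla q(x)=O(\eps)$, so $\beta=1$ along the first part of the orbit. The $x$-component then gives $\nabla h^\eps(\xi)=a'$, which is impossible.

The same two equations show that $-\bar H=\langle a',\xi\rangle-\beta h^\eps-q$ has no critical points, and that this persists as $\beta$ is deformed linearly to $1$. Use the drift $\partial_{\xi_1}-x\cdot\partial_x$ for this deformation, and then deform $q$ linearly to $|x|^2$. By Lemma \ref{lem:action}(2), our family is homotopic to
\[
\langle a',\xi\rangle-h^\eps_{b,s}(\xi)-|x|^2+Q,
\]
which represents $\iota(\sigma\alpha)$.
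\end{proof}

\subsection{Linking the ends of a barbell}\label{sec:linking}

Fix an integer $r\ge1$. We will re-embed the barbell so that $J$ winds $r$ times around $X$, and then move $A'$ around a small meridian of $A$. We reach this position through an isotopy, in order to carry Proposition \ref{prop:model} along.

For $u,u'\in\bR^n$, define an affine symplectomorphism
\[
R_{u,u'}(x,\xi)=\big(x-a'-u'+u,\ \xi-(x-a'-u')\big).
\]
Exactly one point of the zero section is mapped into the zero section, namely $a'+u'$, and its image is $u$. We also have
\begin{equation}\label{eq:shift}
T_{\mu\nu}R_{u,u'}=R_{u+\mu e_2,\,u'+\mu e_2}.
\end{equation}
For $\zeta$ close to $(1,1)$, the map $V_\zeta$ agrees with $R_{-\rho e_1,\rho'e_1}$ near $B'$.

For $\tau\in[0,3]$, define free admissible maps $V^\tau$ and unit vectors $u_\tau$ as follows.
\begin{itemize}
\item On $[0,1]$, $V^\tau$ is $V_{(1,1)}$ with $q$ replaced by $(1-\tau)q$, and $u_\tau=-e_1$.
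\item On $[1,2]$, $V^\tau=T_z$, where $z$ moves in straight lines from $-12\partial_{x_1}$ to $-12\partial_{x_1}+(r+\frac12)\gamma$, and then to $(r+\frac12)\gamma$. Meanwhile $u_\tau$ turns through a quarter circle to $-e_2$.
\item On $[2,3]$, $z$ moves from $(r+\frac12)\gamma$ to $r\gamma$, and $u_\tau=-e_2$.
\end{itemize}
The vector $v$ turns from $\partial_{\xi_1}$ to $\partial_{x_2}$ during the second stage.

\begin{lem}\label{lem:path}
There is an isotopy $g^\tau$ of symplectic embeddings of a neighbourhood of $\Gamma_2$ into $\bR^{2n}$, starting at the inclusion. It is the identity near $B$ and equals $(V^\tau)^{-1}R_{u_\tau,-u_\tau}$ near $B'$. Moreover:
\begin{enumerate}
\item the only solution of $V^\tau g^\tau(p')=g^\tau(p)$ with $p,p'\in\Gamma_2$ is $(p,p')=(u_\tau,\,a'-u_\tau)$;
\item for $\tau<3$, the set $g^\tau(\Gamma_2)$ projects injectively to $X$;
\item the equation $T_{\lambda\gamma}g^3(p')=g^3(p)$ has no solution in $\Gamma_2$ with $\lambda\ge1$ real and $\lambda\neq r$.
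\end{enumerate}
\end{lem}

\begin{proof}
First consider points of $B\cup B'$. Both $B$ and $R_{u_\tau,-u_\tau}(B')$ lie in the ball $O$ of radius $4$ about the origin. For all $\tau$, both $V^\tau$ and its square displace $O$, which gives (1). For $\tau\le2$, the set $V^\tau(O)$ misses $O+\bZ\gamma$, which gives (2). By \eqref{eq:shift}, $T_{\mu\nu}R_{-e_2,e_2}(B')$ meets $B$ only if $|1-\mu|\le1$ and $|1+\mu|\le1$, that is, only if $\mu=0$. This gives (2) for $2\le\tau<3$, and also (3).

Since the balls are contractible, the prescribed isotopy extends to a Hamiltonian isotopy of $\bR^{2n}$. The pair in (1) never includes an endpoint of $J$. So the conditions hold for all pairs, except possibly those with one point in a compact arc interior to $J$. Such pairs, together with the parameter $\tau$ or $\lambda$, form a set of dimension at most $n+2<2n$. The conditions are automatic if $p=p'$ or $\tau=0$. A generic Hamiltonian perturbation near the arc therefore achieves them everywhere.
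\end{proof}

For $\zeta=(\rho,\rho')$ close to $(1,1)$, extend $g^\tau$ to a smooth family $g^\tau_\zeta$ which is the identity near $B$ and equals $(V^\tau)^{-1}R_{\rho u_\tau,-\rho'u_\tau}$ near $B'$. Write $g_\zeta=g^3_\zeta$. By \eqref{eq:shift},
\begin{equation}\label{eq:return}
T_{r\gamma+\mu\nu}\,g_\zeta=R_{-(\rho-\mu)e_2,\,(\rho'+\mu)e_2}\qquad\text{near }B'.
\end{equation}
So we may arrange that $g^\tau_\zeta=g_{\zeta+(\mu,-\mu)}$ whenever $V^\tau=T_{r\gamma+\mu\nu}$ with $\mu$ small.

Fix a small $\eta>0$. Let $S$ be the circle centred at $(1,1)$ through the points
\[
\zeta_+=(1+\eta,\,1-\eta),\qquad\zeta_-=(1-\eta,\,1+\eta),
\]
and set
\[
\Sigma_r=g_{\zeta_-}(\Gamma_1)\ \cup\ \bigcup_{\zeta\in S}g_\zeta(\Gamma_0).
\]
By Lemma \ref{lem:path}, two points of these embedded spines can differ by $\lambda\gamma$, with $\lambda\ge1$, only if they come from near the pair $(-e_2,\,a'+e_2)$. There \eqref{eq:return} applies, and we read off the following.
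\begin{enumerate}
\item[(L1)] Both $\Sigma_r$ and $g_{\zeta_+}(\Gamma_2)$ project injectively to $X$.
\item[(L2)] For all $\mu\ge0$, the translation $T_{r\gamma+\mu\nu}$ displaces $g_{\zeta_-}(\Gamma_1)$.
\item[(L3)] For $\zeta\in S$ and $\mu\ge0$, it displaces $g_\zeta(\Gamma_0)$ unless $(\zeta,\mu)=(\zeta_+,\eta)$.
\end{enumerate}
If $g$ embeds the support of $\varphi$ in $X$, write $g_*\varphi$ for $g\varphi g^{-1}$ extended by the identity.

\begin{defn}\label{def:Phi}
Take a thin barbell for $\alpha$. Let $\Phi_r(\alpha)\in\pi_j\Symp_c(X)$ be the family of loops, indexed by $b\in D^{j-1}$, which first follow $t\mapsto(g_{\zeta_-})_*\phi_{b,1,t}$, then follow $(g_\zeta)_*\psi_b$ as $\zeta$ runs once around $S$, and then retrace the first path.
\end{defn}

This family is supported in an arbitrarily small neighbourhood of $\Sigma_r$. Its class is the top-cell component of the family $(b,\zeta)\mapsto(g_\zeta)_*\psi_b$. Hence $\Phi_r$ is a homomorphism, and it factors through $\pi_{j-1}\Symp_c(W)$. By Lemma \ref{lem:smooth}, its image in $\pi_j\Diff_c(X)$ is zero.

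\begin{lem}\label{lem:local}
Let $\Delta$ be a small disc about $(\zeta_+,\eta)$ in $S\times\bR$. For a thin barbell with its standard isotopy, the family $T_{r\gamma+\mu\nu}(g_\zeta)_*\psi_b$ over $\partial(D^{j-1}\times\Delta)$ has class $\pm\iota(\sigma\alpha)$.
\end{lem}

\begin{proof}
The standard isotopy can be pushed forward to $X$ by (L1). If $V$ is free and displaces $g(\Gamma_0)$, then $V\circ g_*\psi_b$ is free for thin barbells. So we may deform the circle of pairs $(V,g)$, as long as this condition holds and $g(\Gamma_2)$ embeds in $X$.

Near $(\zeta_+,\eta)$, displacement fails exactly on the line $\zeta=(1+\mu,1-\mu)$ in $\bR^3$. The disc $\Delta$ is transverse to this line, so we may replace it by a small transverse disc on which $\mu=\eta$. The resulting pairs are $(V^\tau,g^\tau_\zeta)$ for some $\tau<3$, with $\zeta$ on a small circle about $(1,1)$. Now decrease $\tau$ to $0$. By Lemma \ref{lem:path}(1), displacement can fail only near one pair of points. There $V^\tau g^\tau_\zeta=R_{\rho u_\tau,-\rho'u_\tau}$, which maps a point of $A'$ into $A$ only when $\zeta=(1,1)$.

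Finally, join $(V^0,g^0_\zeta)$ to $(V_\zeta,\mathrm{id})$. Use the maps $V_{\zeta'}$, for $\zeta'$ on the segment from $(1,1)$ to $\zeta$, and embeddings close to the inclusion which are the identity near $B$ and equal $V_{\zeta'}^{-1}V_\zeta$ near $B'$. Proposition \ref{prop:model} gives the result.
\end{proof}

\section{Proofs of the main results}

\subsection{The cylinder}

\begin{prop}\label{prop:cylinder}
Let $r$ range over the odd positive integers prime to the order of the torsion subgroup of $P_j$. Then $\sum_r\Phi_r\colon\bigoplus_rP_j\to\pi_j\Symp_c(X)$ is injective.
\end{prop}

\begin{proof}
Suppose that a finite sum $\sum_i\Phi_i(\alpha_i)$ vanishes, and let $r$ be the largest index which occurs. We must show that $\alpha_r=0$. Translate the sets $\Sigma_i$ with $i<r$ so that all the $\Sigma_i$ lie over disjoint intervals in the coordinate $x_4$. Let $\tilde U_i$ be small neighbourhoods of them, with union $\tilde U$. Represent the sum by a family $\varphi_p$ supported in $U$, in which the summands occupy disjoint discs in $S^j$, and choose a nullhomotopy $\varphi_{p,t}$. We check the two hypotheses of Proposition \ref{prop:obstruction}.

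\emph{Hypothesis (1).} Consider $T_{r\gamma+\mu\nu}\varphi_p$ for $(p,\mu)\in S^j\times[0,\mu_1]$. If $\mu_1$ is large, all the maps $T_{r\gamma+\mu_1\nu}\varphi_{p,t}$ are free, so the class at $\mu=\mu_1$ is zero. By (L2) and (L3), the summands with $i<r$ give no fixed points. The last summand gives fixed points only in the interior of the ball $D^{j-1}\times\Delta$. Hence $[T_{r\gamma}\varphi]$ is, up to sign, the class over the boundary of this ball.

Over the ball, the isotopies $\varphi_{p,t}$ differ from the standard ones by a family of loops in $\Symp_c(X)$. As the ball is contractible, we may assume that this is a single loop. Conjugating the loop by translations changes no time-one map. So by Lemma \ref{lem:action}(3), its only effect is to juxtapose a fixed tame function, which does not change the class. Lemma \ref{lem:local} now gives
\[
[T_{r\gamma}\varphi]=\pm\iota(\sigma\alpha_r).
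\]

\emph{Hypothesis (2).} Let $y$ be a generic vector with vanishing $x_4$- and $\xi_2$-components, chosen before the $\tilde U_i$. By Lemma \ref{lem:action}(3), it is enough to show that
\begin{equation}\label{eq:two}
T_{r\gamma}\circ\varphi_p\circ T_{\mu y}\varphi_{p'}T_{-\mu y}
\end{equation}
is free for all $\mu\ge0$. Call an integer $k$ a \emph{label} of $(i,\mu)$ if $\tilde U_i+\mu y$ meets $\tilde U_i+k\gamma$. A fixed point $w$ of \eqref{eq:two} must be moved by both factors, since $T_{r\gamma}$ displaces $\tilde U$. We may assume that $w$ lies in some $\tilde U_i+\mu y$. Its image under the right-hand factor then lies in both $\tilde U_i+\mu y$ and some $\tilde U_i+k\gamma$. Applying the remaining factors shows that $w\in\tilde U_i+(k+r)\gamma$. So $k$ and $k+r$ are both labels of $(i,\mu)$.

To exclude this, suppose that $z+\mu y=z'+k\gamma$ with $z,z'\in\Sigma_i$. If $\mu=0$ then $k=0$, by (L1). If one of the points comes from $A$ and the other from $B'$, comparing $\xi_2$-coordinates gives $k=\pm i$. For all other pairs, the differences $z-z'$ lie in a set of dimension at most $n+2$. Indeed, two points coming from the same ball differ by a vector in a fixed linear subspace of at most that dimension, while the images of $J$ sweep out a set of dimension at most two. Since $n+2<2n-3$, a generic $y$ forces $\mu=0$ for these pairs.

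By compactness, if the $\tilde U_i$ are small, the labels of each $(i,\mu)$ lie either in $\{0\}$ or in $\{\pm i\}$. Two of them never differ by the odd number $r$. So \eqref{eq:two} is free.

Proposition \ref{prop:obstruction} gives $r\,\sigma\alpha_r=0$. By Theorem \ref{thm:igusa} and the choice of $r$, it follows that $\alpha_r=0$.
\end{proof}

\subsection{From the cylinder to the torus}\label{sec:unwrap}

We unwrap the remaining circle factors one at a time, by a furling argument of a kind familiar in geometric topology. A cutting argument of a related flavour is used in dimension four in \cite{T4}.

\begin{lem}\label{lem:unwrap}
Let $\Lambda=\Lambda'\oplus\bZ\delta$ be a discrete subgroup of $\bR^{2n}$, and put $Y=\bR^{2n}/\Lambda$ and $Y'=\bR^{2n}/\Lambda'$. Let $\ell$ be a linear function with $\ell(\Lambda')=0$ and $\ell(\delta)=1$. Let $\varphi_p$, $p\in S^j$, be a based family in $\Symp_c(Y')$ generated by Hamiltonians with compact support in $\{|\ell|<\frac12\}$. If the induced family on $Y$ is nullhomotopic in $\Symp_c(Y)$, then $\varphi$ is nullhomotopic in $\Symp_c(Y')$.
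\end{lem}

\begin{proof}
Let $\varphi_{p,t}$ be a nullhomotopy on $Y$, with $\varphi_{p,0}=\mathrm{id}$. We first make it Hamiltonian. Its flux up to time $t$ is a smooth function of $(p,t)$ with values in $H^1_c(Y;\bR)$. It vanishes at $t=1$, because flux is a homotopy invariant and $\varphi_p$ is a Hamiltonian family. Choose compactly supported closed forms representing $H^1_c(Y;\bR)$ linearly. Composing $\varphi_{p,t}$ with the time-one flow dual to minus its flux gives the required correction, cf.\ \cite[Chapter 10]{MS}.

Lift the Hamiltonians of this nullhomotopy to $Y'$ and multiply them by $\varsigma(\ell)\,\varsigma(k-\ell)$. Here $k$ is a large integer, and $\varsigma$ is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. The time-one maps form a nullhomotopic based family in $\Symp_c(Y')$.

The vector fields are bounded independently of $k$. So there is a constant $c\in\frac12+\bZ$ such that, near $\{c\le\ell\le k-c\}$, this family agrees with the periodic lift of $\varphi$. In particular it is the identity near $\ell=c$ and $\ell=k-c$. It is therefore the product of a family $\varphi^-$ supported in $\{\ell<c\}$, of $k-2c$ translates of $\varphi$, and of a family $\varphi^+$ supported in $\{\ell>k-c\}$. Up to translation, $\varphi^\pm$ are independent of $k$. Translations are isotopic to the identity, so
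\[
[\varphi^-]+(k-2c)[\varphi]+[\varphi^+]=0\in\pi_j\Symp_c(Y')
\]
for all large $k$. Comparing $k$ with $k+1$ gives $[\varphi]=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:torus}]
Choose a basis of $\Lambda$, and linear symplectic coordinates in which its first element is $\gamma$. Multiplying $x_2$ by $\eps$, fixing $\xi_2$, and multiplying all other coordinates by $\sqrt\eps$ defines conformally symplectic maps of $X$. Conjugating by them shrinks any family in $\Symp_c(X)$ into a thin tube around the circle $\bR\gamma/\bZ\gamma$. A thin enough tube embeds in $Y$, which gives a homomorphism $\pi_j\Symp_c(X)\to\pi_j\Ham_c(Y)$.

Its composition to $\pi_j\Symp_c(Y)$ is injective, by Lemma \ref{lem:unwrap} applied to each of the other basis vectors in turn. Precompose with the injection of Proposition \ref{prop:cylinder}. The resulting classes are smoothly trivial, as noted after Definition \ref{def:Phi}. This proves Theorem \ref{thm:main}. Theorem \ref{thm:torus} consists of the cases $j=1$ and $j=3$.
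\end{proof}

\subsection{Proofs of applications}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
Bundles over $S^2$ with the connected structure group $\Ham(Y)$ are classified by $\pi_1\Ham(Y)$. So (1) follows from Theorem \ref{thm:torus}. Moser's argument gives a fibration
\[
\Symp(Y)\cap\Diff_0(Y)\longrightarrow\Diff_0(Y)\longrightarrow\mathcal S .
\]
Thus the abelian group $\pi_{j+1}\mathcal S$ surjects onto the kernel of $\pi_j\Symp(Y)\to\pi_j\Diff(Y)$, and (2) follows from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:subcritical}]
Take $j=1$. The injective homomorphism $\Phi_1$ factors through the barbell homomorphism $\bZ/2=P_1\to\pi_0\Symp_c(W)$, so the latter is injective. Its image is smoothly trivial by Lemma \ref{lem:smooth}.
\end{proof}

\end{document}
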